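\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\mathrm d}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{Smooth Finsler Spheres with Any Large\\ Finite Number of Closed Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
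For every $n\geq5$ and every integer $N\geq2\lfloor(n+1)/2\rfloor+2$, we construct a smooth Finsler metric on $S^n$, arbitrarily close to the round metric, with exactly $N$ prime closed geodesics. Some of these geodesics are degenerate. This disproves two conjectures of Long: that the number of prime closed geodesics, when finite, is bounded in terms of $n$, and that all of them are then irrationally elliptic. Starting from a Katok metric, we stop a quasi-periodic motion on the space of great circles at finitely many points without creating periodic orbits elsewhere. The proof consists of infinitely many modifications of a generating function. We also obtain, for $n\geq6$, bumpy Finsler metrics on $S^n$ with finitely many prime closed geodesics and positive topological entropy.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a smooth Finsler metric on $S^n$, not necessarily reversible. We write $\mathcal N(F)$ for the number of its prime closed geodesics, counted as closed orbits of the geodesic flow. The multipliers of a closed geodesic are the eigenvalues of its linearized Poincar\'e map. The geodesic is degenerate if $1$ is a multiplier. It is irrationally elliptic if every multiplier has the form $e^{2\pi i\vartheta}$ with $\vartheta$ real and irrational. The metric is bumpy if no closed geodesic, prime or iterated, is degenerate.

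A Riemannian two-sphere has infinitely many prime closed geodesics, by the work of Bangert and Franks~\cite{Bangert,Franks}. The same statement in all dimensions is the subject of the recent preprint~\cite{OpenAI}. Irreversible metrics behave differently. Katok~\cite{Katok73} found Finsler metrics close to the round one with only
\[
 N_n=2\left\lfloor\frac{n+1}{2}\right\rfloor
\]
prime closed geodesics, all irrationally elliptic. Their geometry was studied by Ziller~\cite{Ziller}. Anosov~\cite{Anosov} conjectured that $\mathcal N(F)\geq N_n$ for every $F$. Bangert--Long~\cite{BangertLong} proved this for $n=2$. In higher dimensions it is known for bumpy metrics under curvature or index assumptions; see Wang~\cite{Wang}, Duan--Long--Wang~\cite{DLW} and Ginzburg--G\"urel--Macarini~\cite{GGM}.

A complementary question is whether every metric with $\mathcal N(F)<\infty$ must resemble Katok's examples. Long proposed the following two statements; see~\cite{Long06} and the problem list~\cite{BurnsMatveev}.

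\begin{conjecture}\label{conj}
Let $n\geq2$.
\begin{enumerate}
\item[(a)] There is an integer $q_n$ such that every Finsler metric on $S^n$ satisfies $\mathcal N(F)\leq q_n$ or $\mathcal N(F)=\infty$.
\item[(b)] If $\mathcal N(F)<\infty$, then every prime closed geodesic of $F$ is irrationally elliptic.
\end{enumerate}
\end{conjecture}

For $n=2$, after earlier work of Long--Wang~\cite{LongWang}, both parts were proved by Cristofaro-Gardiner--Hryniewicz--Hutchings--Liu~\cite{CGHHL}, with $q_2=2$. In higher dimensions there are related upper bounds that rest on Floer theory. Shelukhin~\cite{Shelukhin} proved one for Hamiltonian diffeomorphisms, counting fixed points by their local homology. \c{C}ineli--Ginzburg--G\"urel~\cite{CGG} proved one for nondegenerate, centrally symmetric, dynamically convex Reeb flows on spheres; see also their sequel~\cite{CGG2}.

We show that both parts of the conjecture fail in every dimension $n\geq5$.

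\begin{theorem}\label{thm:main}
Let $n\geq5$ and $m\geq2$. Arbitrarily $C^\infty$-close to the round metric on $S^n$ there is a smooth Finsler metric $F$ with
\[
 \mathcal N(F)=N_n+m.
\]
Of its prime closed geodesics, $N_n$ are irrationally elliptic, and the other $m$ have all their multipliers equal to $1$.
\end{theorem}

In particular, no pinching of the flag curvature can restore the conjecture. A variant of the construction shows that even a bumpy metric with exactly $N_n$ closed geodesics can be dynamically far from Katok's examples. On a surface this is excluded by~\cite{Katok80}.

\begin{theorem}\label{thm:entropy}
Let $n\geq6$. Arbitrarily $C^\infty$-close to the round metric on $S^n$ there is a smooth bumpy Finsler metric with $\mathcal N(F)=N_n$ whose geodesic flow has positive topological entropy.
\end{theorem}

Our method does not reach $n=3,4$ or the value $N_n+1$, and it says nothing about Anosov's lower bound. The proof of Theorem~\ref{thm:main} has four steps.

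$\bullet$ First we reduce to a local problem. A Katok metric is given by a function on the space of oriented great circles. Near a suitable invariant three-torus this function is a linear Hamiltonian $y$, whose flow is an irrational translation. It is enough to change $y$ on a compact set so that the new flow has $m$ rest points and no other closed orbit.

$\bullet$ Next we consider Hamiltonians $H_b(\theta,y)$, $\theta\in\T^3$, that are increasing in $y$ and have $m$ slow points, where the speed is about $b$. Such a Hamiltonian is conjugate to $y$ when its level $E$ has mean height $E$. A single slow point makes the mean height singular as $b\to0$. We use slow points of two opposite types, whose singular contributions cancel exactly.

$\bullet$ The third step is the main one. The Hamiltonians $H_b$ do not depend on the other momenta, so the rest points of $H_0$ are not isolated. We therefore pass from $H_b$ to $H_{b/2}$ only on an invariant region of size $1/|\log b|$. The cutoff produces an error in the Hamilton--Jacobi equation. Its mean value varies in $E$ on scales as small as $b$, and it has to be removed by a $C^k$-small change of the Hamiltonian. This is possible because, at a slow point, the energy is a nearly flat function of $y$. A rapidly varying function of $E$ is then a slowly varying function of $y$.

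$\bullet$ Finally we take $b=2^{-j}$ and let $j\to\infty$. The Hamiltonians converge in $C^\infty$. Outside a compact invariant set the limit has irrational linear dynamics. On that set its angles follow a time change of the same translation, which stops at exactly $m$ points.

Taking limits of conjugates of a translation goes back to Anosov--Katok~\cite{AK}. Linear flows with stopping points are classical; see Oxtoby~\cite{Oxtoby} and Kochergin~\cite{Kochergin}. The closest recent constructions are in low dimensions. Wang--Yu--Zhou~\cite{WYZ} obtain mixing disc maps as smooth limits of conjugates of one rotation. Gonz\'alez-Prieto--Miranda--Peralta-Salas--Ramos~\cite{GMPR} use a slow region to amplify a small perturbation in their counterexample to the Hamiltonian Seifert conjecture, and our third step relies on an amplification of this kind as well. No result of these two papers is used below.

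Throughout, $\T=\R/\Z$, and a rest point counts as a closed orbit.

\section{The starting metrics}\label{sec:katok}

In this section we recall Katok's construction~\cite{Katok73,Ziller} and choose its parameters. Write points of $T^*S^n$ as pairs $(x,v)$ of vectors in $\R^{n+1}$ with $|x|=1$ and $x\cdot v=0$. On $\Sigma=\{|v|=1\}$ put $\zeta=x-iv$, so that $\zeta\cdot\zeta=0$. The round geodesic flow is $g_t\zeta=e^{it}\zeta$. Let $\pi:\Sigma\to Q$ be the quotient by this flow. Then $Q$ is a complex quadric of real dimension $2n-2$, and we give it the reduced symplectic form.

For $f\in C^\infty(Q)$ let $\varphi^f$ be its Hamiltonian flow, and set $G_f(x,v)=|v|\,f(\pi(x,v/|v|))$. This function Poisson commutes with $|v|$. Its flow $\Phi^f$ on $\Sigma$ therefore commutes with $g$ and covers $\varphi^f$. For small $\varepsilon>0$, the function $|v|+\varepsilon G_f$ is the dual norm of a Finsler metric $F_{\varepsilon f}$, which tends to the round metric in $C^\infty$ as $\varepsilon\to0$.

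\begin{lemma}\label{lem:lift}
The geodesic flow of $F_{\varepsilon f}$ is smoothly conjugate to $g_t\circ\Phi^f_{\varepsilon t}$. Every closed orbit of this flow lies over a closed orbit of $\varphi^f$. The fibre over a critical point $c$ of $f$ is a single closed orbit of period $T=2\pi/(1+\varepsilon f(c))$, and its multipliers are the eigenvalues of $D\varphi^f_{\varepsilon T}(c)$.
\end{lemma}

\begin{proof}
The flow of $|v|+\varepsilon G_f$ preserves $|v|$ and commutes with the scaling of $v$. Radial projection from its unit level to $\Sigma$ gives the conjugacy. Over a critical point we have $\dd G_f=f(c)\,\dd|v|$, so $\Phi^f_s=g_{f(c)s}$ there. The remaining statements hold because $\pi$ carries the flow to $\varphi^f_{\varepsilon t}$.
\end{proof}

Let $n\geq5$ and $d=N_n/2\geq3$. Let $A\in\mathfrak{so}(n+1)$ rotate $d$ orthogonal planes with the speeds
\[
 \lambda_1=1,\qquad\lambda_2=2^{1/3},\qquad\lambda_3=2^{2/3},\qquad\lambda_i=i\quad(4\leq i\leq d).
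\]
Define $f_0$ by $G_{f_0}=v\cdot Ax$. Then $\Phi^{f_0}_s\zeta=e^{sA}\zeta$.

\begin{proposition}\label{prop:katok}
For small transcendental $\varepsilon>0$, the metric $F_{\varepsilon f_0}$ has exactly $N_n$ prime closed geodesics. They lie over critical points of $f_0$ and are irrationally elliptic.
\end{proposition}

\begin{proof}
The eigenvalues $i\lambda$ of $A$ are simple. The flow multiplies the corresponding component of $\zeta$ by $e^{it(1+\varepsilon\lambda)}$. The numbers $\lambda$ are algebraic, so $(1+\varepsilon\lambda')/(1+\varepsilon\lambda)$ is irrational for $\lambda'\ne\lambda$. Hence $\zeta$ is periodic exactly when it lies in one eigenline. The condition $\zeta\cdot\zeta=0$ excludes $\lambda=0$ and leaves $2d$ orbits. Their multipliers are $\exp\bigl(\pm2\pi i\,\varepsilon(\lambda'-\lambda)/(1+\varepsilon\lambda)\bigr)$ with $\lambda'\neq\pm\lambda$, and none of these is a root of unity.
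\end{proof}

We next choose coordinates. Write $\theta=(t,q)\in\T\times\T^2$, with conjugate momenta $(p_0,p_1,p_2)$. Given $\alpha\in\R^2$, put
\[
 y=p_0+\alpha_1p_1+\alpha_2p_2,\qquad D=\partial_t+\alpha_1\partial_{q_1}+\alpha_2\partial_{q_2}.
\]
Then $(\theta,y,p_1,p_2)$ are coordinates on $T^*\T^3$, and the Hamiltonian vector field of $y$ is $D$.

\begin{lemma}\label{lem:chart}
There is a $\varphi^{f_0}$-invariant open set $U\subset Q$, symplectomorphic to a product $\T^3\times B^3\times B^{2n-8}\subset T^*\T^3\times\R^{2n-8}$ with small balls centred at the origin, on which $f_0=c_*+\omega_*y$. Here $c_*$ and $\omega_*\neq0$ are constants, and $\alpha$ satisfies
\begin{equation}\label{eq:dioph}
 \dist(\ell\cdot\alpha,\Z)\geq c|\ell|^{-2}\qquad(\ell\in\Z^2\setminus\{0\})
\end{equation}
for some $c>0$.
\end{lemma}

\begin{proof}
The closure of $\{e^{sA}\}$ is a three-torus. It acts on $Q$ in a Hamiltonian way, with kernel contained in $\{\pm I\}$. The quotient torus acts effectively, so it has a free orbit. By the equivariant normal form~\cite{GS}, a neighbourhood of this orbit is a product as stated, on which the torus translates $\theta$. In an integral basis of the Lie algebra, the coordinates of $A$ are proportional to a $\Q$-basis of $\Q(2^{1/3})$. Write them as $\omega_*(1,\alpha)$.

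For $\ell\neq0$ let $\ell_0$ be an integer nearest to $\ell\cdot\alpha$. The number $\ell\cdot\alpha-\ell_0$ is nonzero and lies in a fixed fractional ideal, so its norm is bounded away from zero. Its two other conjugates are $O(|\ell|)$. This gives \eqref{eq:dioph}.
\end{proof}

The factor $B^{2n-8}$ will enter through one real parameter, which we call $p_3$. Put $p=(p_1,p_2,p_3)$ and
\[
 X=\T^3\times\R\times\R^3\ni(\theta,y,p).
\]
A function on $X$ is a family of Hamiltonians on $T^*\T^3$. By its flow we mean the resulting flow on $X$, along which $p_3$ is constant. Sections~\ref{sec:gen}--\ref{sec:limit} prove the following local statement.

\begin{proposition}\label{prop:local}
Let $\alpha$ satisfy \eqref{eq:dioph} and let $m\geq2$. There is $H\in C^\infty(X)$, with $H-y$ compactly supported, whose only closed orbits are $m$ rest points. These points lie in $\{p_3=0\}$. At each of them the differential of $H$ on $X$ vanishes, and the Hessian is a multiple of $\dd t^2$.
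\end{proposition}

\section{Generating functions and the model family}\label{sec:gen}

We first describe a class of Hamiltonians without closed orbits. Write $\nabla=(\partial_{q_1},\partial_{q_2},0)$. To a smooth function $u(\theta,E,P)$ on $\T^3\times\R\times\R^3$ associate the map
\[
 \Psi_u(\theta,E,P)=(\theta,\;E+Du,\;P+\nabla u)\in X.
\]
Call $u$ \emph{admissible} if it has compact support and $\Psi_u$ is a local diffeomorphism. On each fibre $\R^4$ the map $\Psi_u$ is then proper, hence a covering, hence a diffeomorphism. So we may define $H[u]\in C^\infty(X)$ by
\[
 H[u]\circ\Psi_u=E.
\]
It equals $y$ outside a compact set.

\begin{lemma}\label{lem:HJ}
If $u$ is admissible, the flow of $H[u]$ preserves every torus $\Psi_u(\T^3\times\{(E,P)\})$ and has no closed orbit.
\end{lemma}

\begin{proof}
Fix $P_3$ and write $P'=(P_1,P_2)$. On the universal cover consider the generating function
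\[
 S=(E-\alpha\cdot P')\,t+P'\cdot q+u.
\]
It satisfies $H[u](\theta,\partial_\theta S)=E$, and its mixed Hessian in $\theta$ and $(E,P')$ is invertible. By Jacobi's theorem~\cite[\S47]{Arnold}, the quantities $E$, $P'$ and $\partial_{P'}S=q-\alpha t+\partial_{P'}u$ are constant along orbits, while $\partial_ES=t+\partial_Eu$ grows at unit speed. A closed orbit of period $T>0$ would give $(T,\alpha T)\in\Z^3$, contrary to \eqref{eq:dioph}.
\end{proof}

We now build the model. Fix an even smooth function $\psi:\R\to[0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. For $|z|\leq1$ and small $b>0$ set
\[
 e_0(z)=z\exp(-1/z^2),\qquad e_b(z)=e_0(z)+bz\,\psi\bigl(e_0(z)/b\bigr).
\]
These functions are odd. Moreover $|e_0|\leq|e_b|\leq|e_0|+b$, and $e_b=e_0$ where $|e_0|\geq b$. We have $e_0'\geq|e_0|$ and
\[
 e_b'=e_0'\bigl(1+z\psi'(e_0/b)\bigr)+b\,\psi(e_0/b).
\]
Since $z$ is small wherever $\psi'(e_0/b)\neq0$, it follows that
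\begin{equation}\label{eq:lower}
 e_b'\geq c\,(|e_0|+b)
\end{equation}
with $c>0$ independent of $b$.

For $s\geq0$, $|y|\leq\frac12$ and $b\geq0$ define
\[
 h_b(s,y)=(1+y)s+e_b\bigl(\log(1+y)\bigr).
\]
Then $\partial_yh_b>0$ except when $b=s=y=0$. Fix a small $s_0>0$, and let $b$ be small compared with $s_0$. For $0\leq s\leq2s_0$ and $|E|\leq s_0/8$, the equation $h_b(s,y)=E$ has a unique solution $y_b(s,E)$. It tends to zero uniformly as $s_0\to0$, so we may assume $|y_b|\leq\frac14$. Put $z_b=\log(1+y_b)$. If $s\geq s_0/2$, then $|e_b(z_b)|\geq s_0/8$, so $y_b$ is smooth and independent of $b$ there. For $b>0$, implicit differentiation gives
\begin{equation}\label{eq:key}
 \partial_Ey_b=\frac1{\partial_yh_b}=-\partial_sz_b,\qquad z_b(0,E)=e_b^{-1}(E).
\end{equation}

Choose distinct points $\theta_1,\dots,\theta_m\in\T^3$, which we call the slow points. In coordinates centred at $\theta_i$ put
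\[
\begin{aligned}
 a_i&=(m-1)(t^2+q_1^4+q_2^4),&\sigma_i&=+1\qquad(i<m),\\
 a_m&=t^2+q_1^4+q_2^4,&\sigma_m&=-1.
\end{aligned}
\]
Take $s_0$ so small that the sets $\{a_i\leq3s_0\}$ are embedded and disjoint. Outside the $i$-th set we put $a_i=+\infty$. Since $\frac12+\frac14+\frac14=1$, we have
\begin{equation}\label{eq:vol}
 \vol\{a_i<s\}=c_is\quad(0\leq s\leq3s_0),\qquad c_1+\dots+c_{m-1}=c_m,
\end{equation}
for constants $c_i>0$. Let $\psi_i=\psi(a_i/2s_0)$.

\begin{lemma}\label{lem:balance}
For $b>0$, the function
\[
 V(E)=\sum_{i=1}^m\int_{\T^3}\psi_i\,\sigma_i\,y_b(a_i,\sigma_iE)\,\dd\theta
\]
is smooth and independent of $b$. If $s_0$ is small, then $V'<1$.
\end{lemma}

\begin{proof}
By \eqref{eq:vol} we have $V(E)=c_m\bigl(I_b(E)-I_b(-E)\bigr)$, where $I_b(E)=\int_0^{2s_0}\psi(s/2s_0)\,y_b(s,E)\,\dd s$. Using \eqref{eq:key} and integrating by parts, we get
\[
 I_b'(E)=e_b^{-1}(E)+\int_{s_0}^{2s_0}z_b(s,E)\,\partial_s\bigl[\psi(s/2s_0)\bigr]\,\dd s.
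\]
The first term is odd in $E$, so it cancels in $V'(E)=c_m\bigl(I_b'(E)+I_b'(-E)\bigr)$. The second is smooth, independent of $b$, and tends to zero with $s_0$. Finally $V(0)=0$.
\end{proof}

With $\psi_0=1-\sum_{i\geq1}\psi_i$, define
\[
 Y_b(\theta,E)=\sum_{i=1}^m\psi_i\,\sigma_i\,y_b(a_i,\sigma_iE)+\frac{\psi_0}{\int\psi_0\,\dd\theta}\,\bigl(E-V(E)\bigr).
\]
For $b>0$ this function is smooth, and
\begin{equation}\label{eq:mean}
 \partial_EY_b>0,\qquad\int_{\T^3}Y_b(\theta,E)\,\dd\theta=E.
\end{equation}
Let $H_b(\theta,\cdot)$ be the inverse of $Y_b(\theta,\cdot)$. Over the set where every $a_i$ exceeds $s_0/2$, it is smooth and independent of $b$. Over $\{a_i<s_0\}$ it is given by
\begin{equation}\label{eq:model}
 H_b(\theta,y)=\sigma_i\,h_b\bigl(a_i(\theta),\sigma_iy\bigr),
\end{equation}
and there we use this formula for all $|y|<\frac12$. In this way all $H_b$, including $H_0$, are smooth functions on one open set $\Omega\subset\T^3\times\R$. The derivative $\partial_yH_0$ is positive except at the $m$ points $(\theta_i,0)$. At those points $\dd H_0=0$ and the Hessian is a multiple of $\dd t^2$.

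Put $E_0=s_0/10$. By \eqref{eq:dioph} and \eqref{eq:mean}, for $b>0$ there is a unique smooth function $u_b(\theta,E)$, $|E|\leq E_0$, with
\[
 Du_b=Y_b-E,\qquad\int_{\T^3}u_b\,\dd\theta=0.
\]
If an admissible $u$ equals $u_b$ on a set $\T^3\times B$, then $H[u]=H_b$ on $\Psi_u(\T^3\times B)$.

\begin{lemma}\label{lem:start}
For each small $b>0$ there is an admissible $u$ that equals $u_b$ for $|E|\leq E_0/2$ and $|P|\leq1$.
\end{lemma}

\begin{proof}
Set $\widetilde u(\theta,E)=u_b(\theta,0)+\int_0^E\psi(s/E_0)\,\partial_Eu_b(\theta,s)\,\dd s$ for $E\in\R$. This function is bounded with all its derivatives. Let $u=\psi(E/R)\,\psi(|P|/R)\,\widetilde u$. Up to an error $O(1/R)$, the Jacobian matrix of $\Psi_u$ in $(E,P)$ is bounded and triangular. Its first diagonal entry is a convex combination of $1$ and $\partial_EY_b$, and the others are $1$. It is therefore invertible for large $R$.
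\end{proof}

\section{Estimates near the slow points}\label{sec:est}

In this section and the next, $b=2^{-j}$ and $j$ is large. We write $A\lesssim B$ if $|A|\leq Cj^CB$, where $C$ is independent of $j$ and of the point. The constant may depend on the number of derivatives taken and on the exponents $\gamma,\nu$ fixed below.

Let $\chi:\R\to[0,1]$ be an even cutoff, with each derivative $\lesssim1$, that passes from $1$ to $0$ in the middle third of $[\frac1{j+1},\frac1j]$. Put
\[
 \beta(P)=b\bigl(1-\tfrac12\chi(|P|)\bigr)\in[b/2,b].
\]
We regard
\[
 Y=Y_{\beta(P)}(\theta,E),\qquad u_\beta=u_{\beta(P)}(\theta,E),\qquad W=(\partial_yH_{\beta(P)})(\theta,Y)=\frac1{\partial_EY}
\]
as functions of $(\theta,E,P)$, for $|E|\leq E_0$.

Every derivative of $e_0$ satisfies
\begin{equation}\label{eq:e0}
 e_0^{(l)}\lesssim|e_0|+b.
\end{equation}
Indeed $|e_0^{(l)}|\leq C|z|^{-3l}|e_0|$. This gives the bound if $z^{-2}\leq2j$. Otherwise the right side is at most $C\exp(-1/(2z^2))\leq Cb$. Consequently all derivatives of $e_0/\beta$ in $z$ and $P$ are $\lesssim1$ where $|e_0|\leq b$, and
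\begin{equation}\label{eq:eb}
 e_{\beta(P)}(z)-e_0(z)\lesssim b,\quad\text{together with all derivatives in $z$ and $P$.}
\end{equation}
In particular $H_b\to H_0$ in $C^\infty$ as $j\to\infty$.

Introduce the weights
\[
 \mu=|E|+b,\qquad\Lambda=\mu+\min\{s_0,a_1(\theta),\dots,a_m(\theta)\}.
\]
By \eqref{eq:vol},
\begin{equation}\label{eq:L1}
 \int_{\T^3}\Lambda^{-1}\,\dd\theta\lesssim1.
\end{equation}
A \emph{scaled derivative} of a function $F(\theta,E,P)$ is an expression
\[
 \mu^{l_1/2+|l_2|/4+l_3}\;\partial_t^{l_1}\partial_q^{l_2}\partial_E^{l_3}\partial_P^{l_4}F.
\]
For a positive weight $M$, write $F\in\cS(M)$ if $F$ and all its scaled derivatives are $\lesssim M$. We use the same notation on subsets. The Leibniz rule gives $\cS(M)\cS(M')\subset\cS(MM')$.

\begin{lemma}\label{lem:Y}
We have $Y\in\cS(1)$, $W\in\cS(\Lambda)$, $W^{-1}\in\cS(\Lambda^{-1})$ and $\partial_PY\in\cS(b/\Lambda)$.
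\end{lemma}

\begin{proof}
Only the sets $\{a_i<s_0\}$ need an argument. There $\sigma_iE=(1+\sigma_iY)a_i+e_\beta(z)$ with $z=\log(1+\sigma_iY)$. Hence $a_i+|e_0(z)|+b$ is comparable to $\Lambda$, and \eqref{eq:lower} gives $W\geq c\Lambda$.

The scaled derivatives of $a_i$ are at most $C(a_i+\mu)$. Let $G=H_{\beta(P)}(\theta,y)-E$. By \eqref{eq:e0} and \eqref{eq:eb}, every scaled derivative of every $\partial_y^lG$ is $\lesssim\Lambda$ at $y=Y$. It is $\lesssim b$ if it contains a derivative in $P$. Differentiating the identity $G=0$ repeatedly and dividing by $W$ gives $Y\in\cS(1)$ by induction on the order. The other claims follow from the chain rule and the formula $\partial_PY=-\partial_PG/W$.
\end{proof}

The next lemma sums the small divisors in the manner of R\"ussmann~\cite{Russmann}.

\begin{lemma}\label{lem:cohom}
Let $F\in\cS(b^\nu/\Lambda)$ on $\T^3\times J\times\R^3$, where $J$ is an interval. Then its mean $\overline F$ over $\T^3$ lies in $\cS(b^\nu)$. The solution of $Dw=F-\overline F$ with mean zero satisfies
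\[
 w\in\cS(b^\nu\mu^{-1/2}),\qquad\nabla w\in\cS(b^\nu\mu^{-3/4}).
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:L1}. Fix $(E,P)$, put $\delta=\mu^{1/4}$, and expand $F$ and $w$ in Fourier series in $q$. Integration by parts and \eqref{eq:L1} give
\[
 \int_\T|F_\ell(t)|\,\dd t\lesssim b^\nu(1+\delta|\ell|)^{-3}.
\]
For $\ell\neq0$, the periodic solution of $w_\ell'+2\pi i(\ell\cdot\alpha)w_\ell=F_\ell$ is bounded by $C\int|F_\ell|\,\dd t/\dist(\ell\cdot\alpha,\Z)$. Also $|w_0|\leq2\int|F_0|\,\dd t$.

By \eqref{eq:dioph}, the $O(K^2)$ points $\ell\cdot\alpha\in\T$ with $|\ell|\leq K$ are $c'K^{-2}$-separated, and $0$ is one of them. Thus
\[
 \sum_{0<|\ell|\leq K}\frac1{\dist(\ell\cdot\alpha,\Z)}\leq CK^2\log(2K).
\]
Summing over the dyadic ranges $K=2^i/\delta$, $i\geq0$, yields $w\lesssim b^\nu\delta^{-2}$. Differentiation commutes with the solution operator, so the same bound holds for all scaled derivatives.
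\end{proof}

Apply this lemma to the equations $D\partial_Eu_\beta=W^{-1}-1$ and $D\partial_Pu_\beta=\partial_PY$. We obtain
\begin{equation}\label{eq:du}
 \partial_E\nabla u_\beta\in\cS(\mu^{-3/4}),\qquad\partial_P\nabla u_\beta\in\cS(b\mu^{-3/4}).
\end{equation}
Since $\beta=b$ for $|P|\geq1$, integration in $P$ gives
\begin{equation}\label{eq:diff}
 D(u_\beta-u_b)\in\cS(b/\Lambda),\qquad\nabla(u_\beta-u_b)\in\cS(b\mu^{-3/4}).
\end{equation}

Now fix $\gamma\in(0,\frac18]$ and put
\[
 \tau=b^{4\gamma},\qquad\xi_i=\nabla u_b(\theta_i,\tau)\in\R^3.
\]

\begin{lemma}\label{lem:holder}
We have $\nabla u_\beta\in\cS(1)$. For each fixed $C'$,
\[
 \nabla u_\beta-\xi_i\in\cS(b^\gamma)\qquad\text{on }\{a_i\leq C'\tau,\ |E|\leq C'\tau\}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cohom}, applied to $Y-E$, all derivatives of $u_\beta$ are $\lesssim1$ at $E=\pm E_0$. Integrating the first estimate in \eqref{eq:du} from the nearer endpoint gives $\nabla u_\beta\lesssim1$.

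We claim that every scaled derivative of $\nabla u_\beta$ of positive order is $\lesssim\mu^{1/4}$. If it involves $E$ or $P$, this is \eqref{eq:du}. Otherwise it has the form $\mu^\kappa\partial_t^{l_1}\partial_q^{l_2}\nabla u_\beta$ with $\kappa\geq\frac14$, and the same integration gives
\[
 \partial_t^{l_1}\partial_q^{l_2}\nabla u_\beta\lesssim1+\int_{|E|}^{E_0}(s+b)^{-3/4-\kappa}\,\dd s\lesssim\mu^{1/4-\kappa}.
\]
This proves the claim.

On the set in the statement we have $\mu^{1/4}\lesssim b^\gamma$, so only the value of $\nabla u_\beta-\xi_i$ remains to be bounded. First replace $\beta$ by $b$. Then move $E$ to $\tau$. Finally move $\theta$ to $\theta_i$, which changes $t$ by $O(\tau^{1/2})$ and $q$ by $O(\tau^{1/4})$. By \eqref{eq:diff}, \eqref{eq:du} and the claim, respectively, each of these operations changes the value by $\lesssim\tau^{1/4}=b^\gamma$.
\end{proof}

\section{The correction of the generating function}\label{sec:step}

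The function $u_\beta$ interpolates between $u_b$ and $u_{b/2}$. However, $P$ is not a uniformly smooth function of $(\theta,y,p)$, so the Hamiltonian defined by $u_\beta$ need not be close to $H_b$ in $C^k$. In this section we correct $u_\beta$ so that it solves, to any prescribed order in $b$, the Hamilton--Jacobi equation of a Hamiltonian that is close to $H_b$.

Let $\cG_i^\nu$ be the class of functions $g(y,p)$ that are $\lesssim b^\nu$ together with all their \emph{ordinary} derivatives, and that are supported in
\[
 \bigl|e_0\bigl(\log(1+\sigma_iy)\bigr)\bigr|\leq C\tau
\]
for some $C$ independent of $j$. We regard such a $g$ as a function on $\Omega\times\R^3$ by setting it equal to zero for $a_i\geq s_0$. This extension is smooth for large $j$, because $|e_0(z_b)|\geq s_0/8$ when $s\geq s_0/2$. By \eqref{eq:eb},
\[
 k_i(y,p)=\sigma_i\,\bigl(e_{\beta(p-\xi_i)}-e_b\bigr)\bigl(\log(1+\sigma_iy)\bigr)
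\]
belongs to $\cG_i^1$. By \eqref{eq:model},
\begin{equation}\label{eq:ki}
 H_{\beta(P)}(\theta,y)=H_b(\theta,y)+\sum_ik_i(y,P+\xi_i).
\end{equation}

\begin{lemma}\label{lem:comp}
On a region $|E|\leq C'\tau$, let $\widetilde y,\widetilde p$ be functions of $(\theta,E,P)$ such that $\widetilde y-Y$ and $\widetilde p-P-\nabla u_\beta$ lie in $\cS(b^\gamma)$. Then
\[
 \partial_yH_b(\theta,\widetilde y)-\partial_yH_b(\theta,Y)\in\cS(b^\gamma\Lambda).
\]
For $g\in\cG_i^\nu$, the function $g(\widetilde y,\widetilde p)$ lies in $\cS(b^\nu)$ and vanishes unless $a_i\leq C\tau$. Moreover,
\[
 g(\widetilde y,\widetilde p)-g(Y,P+\xi_i)\in\cS(b^{\nu+\gamma}).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:e0}, the function $\log(|e_0|+b)$ has Lipschitz constant $\lesssim1$. For large $j$, the quantity $|e_0|+b$ therefore changes by at most a factor $2$ as $y$ runs from $Y$ to $\widetilde y$. As in the proof of Lemma~\ref{lem:Y}, it follows that $\partial_y^2H_b\in\cS(\Lambda)$ uniformly along this segment. Integration gives the first claim.

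Suppose that $a_i<s_0$ and that the segment meets the projection of $\supp g$ to the $y$-axis. Then $|e_0|\leq C\tau$ at $y=Y$, and the equation $H_\beta(\theta,Y)=E$ gives $a_i\leq C\tau$. On this set $\widetilde p-P-\xi_i\in\cS(b^\gamma)$ by Lemma~\ref{lem:holder}. The remaining claims follow from the chain rule, after integrating $\dd g$ from $(Y,P+\xi_i)$ to $(\widetilde y,\widetilde p)$.
\end{proof}

For $g\in\cG_1^{1+\gamma}$ and a function $w(\theta,E,P)$ put
\[
 K_g=H_b+\sum_ik_i+g,\qquad
 R(w,g)=K_g\bigl(\theta,\;Y+Dw,\;P+\nabla u_\beta+\nabla w\bigr)-E.
\]

\begin{lemma}\label{lem:approx}
Fix $\nu$. For large $j$ there are $g\in\cG_1^{1+\gamma}$ and a smooth function $w$ on $\{|E|\leq2\tau\}$ such that $R(w,g)\in\cS(b^\nu)$ and
\begin{equation}\label{eq:w}
 Dw\in\cS(b^{1+\gamma}/\Lambda),\qquad\nabla w\in\cS(b^{1+\gamma}\mu^{-3/4}).
\end{equation}
The function $w$ vanishes for $|P|$ outside a compact subset of $(\frac1{j+1},\frac1j)$.
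\end{lemma}

\begin{proof}
By \eqref{eq:ki} and Lemma~\ref{lem:comp},
\[
 R(0,0)=\sum_i\bigl(k_i(Y,P+\nabla u_\beta)-k_i(Y,P+\xi_i)\bigr)\in\cS(b^{1+\gamma})
\]
on any region $|E|\leq C'\tau$. Suppose now that $g\in\cG_1^{1+\gamma}$, that \eqref{eq:w} holds, and that $R=R(w,g)\in\cS(b^\kappa)$ on $|E|\leq2\rho$. Here $\kappa\geq1+\gamma$ and $\rho$ is a fixed multiple of $\tau$. We will improve $\kappa$ to $\kappa+\gamma$ on $|E|\leq\rho$. The number of such steps needed to reach $\nu$ is independent of $j$, so this proves the estimates.

\emph{Removing the mean.} By Lemmas~\ref{lem:Y} and~\ref{lem:cohom},
\[
 M(E,P)=\psi(E/2\rho)\int_{\T^3}\frac RW\,\dd\theta\in\cS(b^\kappa).
\]
Extend $M$ by zero for $|E|\geq2\rho$. With $z=\log(1+y)$, define $\widehat g$ by
\[
 \widehat g(y,P+\xi_1)=-\frac1{c_1}\,\frac{\partial}{\partial z}\Bigl[M\bigl(e_{\beta(P)}(z),P\bigr)\Bigr].
\]
In this expression each $E$-derivative of $M$ costs a factor $(|e_\beta|+b)^{-1}$. By the chain rule it is multiplied by a derivative of $e_\beta$, which is $\lesssim|e_\beta|+b$ by \eqref{eq:e0} and \eqref{eq:eb}. Hence $\widehat g\in\cG_1^\kappa$. This is where the flatness of $e_0$ is needed. By \eqref{eq:vol} and \eqref{eq:key},
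\[
 \int_{\T^3}\frac{\widehat g(Y,P+\xi_1)}W\,\dd\theta
 =\int_0^{s_0}\frac{\partial}{\partial s}\Bigl[M\bigl(e_\beta(z_\beta(s,E)),P\bigr)\Bigr]\dd s=-M(E,P).
\]
So for $|E|\leq\rho$ the right side of
\begin{equation}\label{eq:lin}
 D\widehat w=-\frac{R+\widehat g(Y,P+\xi_1)}W
\end{equation}
has mean zero. Let $\widehat w$ be the solution with mean zero. Then $D\widehat w\in\cS(b^\kappa/\Lambda)$, and Lemma~\ref{lem:cohom} gives $\nabla\widehat w\in\cS(b^\kappa\mu^{-3/4})$. Thus $w+\widehat w$ again satisfies \eqref{eq:w}.

\emph{The new remainder.} For $0\leq s\leq1$ let
\[
 \widetilde y_s=Y+D(w+s\widehat w),\qquad\widetilde p_s=P+\nabla(u_\beta+w+s\widehat w).
\]
Since $\Lambda\geq\mu\geq b$, these functions satisfy the hypotheses of Lemma~\ref{lem:comp}. Using \eqref{eq:lin}, we find
\begin{align*}
 R(w+\widehat w,g+\widehat g)
 &=D\widehat w\int_0^1\bigl(\partial_yK_g(\theta,\widetilde y_s,\widetilde p_s)-W\bigr)\dd s
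 +\nabla\widehat w\cdot\int_0^1\partial_pK_g(\theta,\widetilde y_s,\widetilde p_s)\,\dd s\\
 &\qquad+\bigl(\widehat g(\widetilde y_1,\widetilde p_1)-\widehat g(Y,P+\xi_1)\bigr).
\end{align*}
By \eqref{eq:ki} we have $W=\partial_yH_b(\theta,Y)+\sum_i\partial_yk_i(Y,P+\xi_i)$. Lemma~\ref{lem:comp} then shows that the first integrand lies in $\cS(b^\gamma\Lambda)$, so the first term lies in $\cS(b^{\kappa+\gamma})$. The second integrand lies in $\cS(b)$, because $H_b$ does not depend on $p$. The second term therefore lies in $\cS(b^{\kappa+1}\mu^{-3/4})\subset\cS(b^{\kappa+1/4})$. The third lies in $\cS(b^{\kappa+\gamma})$ by Lemma~\ref{lem:comp}. This completes the step.

\emph{The support.} Let $A\subset\R^3$ be a closed set containing $\supp\dd\beta$, and suppose that $w(\cdot,\cdot,P)$ and $g(\cdot,P+\xi_1)$ vanish for $P\notin A$. By Lemmas~\ref{lem:holder} and~\ref{lem:comp}, $R(w,g)$ vanishes when $\dist(P,A)>Cj^Cb^\gamma$. The same is then true of $\widehat w$ and $\widehat g(\cdot,P+\xi_1)$. Starting from $A=\supp\dd\beta$, the total enlargement is $\lesssim b^\gamma$, which is $o(j^{-2})$. By the choice of $\chi$, this proves the last assertion.
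\end{proof}

The remainder need not be removed, because we can define the new Hamiltonian by the corrected generating function. Let
\[
 B_j=\{(E,P):|E|\leq1/j,\ |P|\leq1/j\}.
\]

\begin{proposition}\label{prop:step}
For every $k\geq1$ there is $j(k)$ with the following property. Let $j\geq j(k)$ and $b=2^{-j}$, and let $u$ be admissible and equal to $u_b$ on $\T^3\times B_j$. Then there is an admissible $u'$, equal to $u$ outside $\T^3\times B_j$ and to $u_{b/2}$ on $\T^3\times B_{j+1}$, such that
\[
 \|H[u']-H[u]\|_{C^k}\leq b^{1/2}.
\]
\end{proposition}

\begin{proof}
The parameters are chosen in the order $k$, then $\gamma$ and $\nu$, then $j$. Take $w$ and $g$ from Lemma~\ref{lem:approx}. On $\T^3\times B_j$ set
\[
 u'=u_\beta+v,\qquad v=(\chi(E)-1)(u_\beta-u_b)+\psi(E/2\tau)\,w.
\]
For large $j$, this function equals $u_b$ near the boundary and equals $u_{b/2}$ on $\T^3\times B_{j+1}$. Extend it by $u$.

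We first check admissibility. The last components of $\Psi_{u'}$ are $y=Y+Dv$ and $p=P+\nabla u_\beta+\nabla v$. By \eqref{eq:diff} and \eqref{eq:w},
\[
 Dv\in\cS(b/\Lambda),\qquad\nabla v\in\cS(b\mu^{-3/4}),\qquad\partial_EDv\lesssim b^\gamma/\Lambda.
\]
For the last bound we used that $\mu\geq1/(j+1)$ on the support of $\chi(E)-1$. Together with Lemma~\ref{lem:Y} and \eqref{eq:du}, this gives
\[
 W\partial_Ey-1\lesssim b^\gamma,\qquad W\partial_Py\lesssim b,\qquad
 \partial_Ep\lesssim b^{-3/4},\qquad\partial_Pp-I\lesssim b^{1/4}.
\]
The Jacobian determinant is therefore
\[
 \det(\partial_Pp)\,\bigl(\partial_Ey-\partial_Py\,(\partial_Pp)^{-1}\partial_Ep\bigr)=W^{-1}(1+o(1))
\]
uniformly as $j\to\infty$. So $u'$ is admissible.

The bijections $\Psi_u$ and $\Psi_{u'}$ agree outside $\T^3\times B_j$. Hence they map this set onto the same set. Outside the image we have $H[u']=H[u]$, and on it $H[u]=H_b$.

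On $\T^3\times B_j$ the functions $y$ and $p-P$ lie in $\cS(1)$, and the inverse of the Jacobian determinant is $\lesssim1$. The chain rule and Cramer's rule give an exponent $C_k\geq1$, depending only on $k$, with the following property:
\begin{equation}\label{eq:transfer}
 F\circ\Psi_{u'}\in\cS(M)\quad\Longrightarrow\quad(\partial^lF)\circ\Psi_{u'}\lesssim M\mu^{-C_k}\quad(|l|\leq k).
\end{equation}
Here $\partial^l$ is an ordinary derivative on $X$, and the implication holds on any subset. Choose
\[
 \nu=C_k+1,\qquad\gamma=\frac1{16(C_k+1)}.
\]

For $|E|\leq\tau$ we have $u'=u_\beta+w$, so
\[
 (K_g-H[u'])\circ\Psi_{u'}=R(w,g)\in\cS(b^\nu).
\]
Since $\mu\geq b$, \eqref{eq:transfer} shows that the derivatives of $K_g-H[u']$ up to order $k$ are $\lesssim b$. So are those of $K_g-H_b$.

For $|E|\geq\tau$ we use $D(u'-u_b)\in\cS(b/\Lambda)$. The ordinary derivatives of $H_b$ are $\lesssim1$, so
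\[
 (H_b-H[u'])\circ\Psi_{u'}=H_b\bigl(\theta,Y_b+D(u'-u_b)\bigr)-H_b(\theta,Y_b)\in\cS(b/\mu).
\]
By \eqref{eq:transfer}, the derivatives of $H_b-H[u']$ up to order $k$ are $\lesssim b\,\tau^{-C_k-1}=b^{3/4}$.

Thus $\|H[u']-H[u]\|_{C^k}\leq Cj^Cb^{3/4}$, with $C$ independent of $j$ and $u$. This is at most $b^{1/2}$ for large $j$.
\end{proof}

\section{The limit Hamiltonian}\label{sec:limit}

We now repeat the correction infinitely often and then return to the sphere.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Put $b_j=2^{-j}$. Choose a large $j_0$, and integers $k_j\to\infty$ such that $j\geq j(k_j)$ for all $j\geq j_0$. Start with the function given by Lemma~\ref{lem:start} for $b=b_{j_0}$, and apply Proposition~\ref{prop:step} repeatedly. We obtain admissible functions $u^{(j)}$, equal to $u_{b_j}$ on $\T^3\times B_j$, whose Hamiltonians $H^{(j)}=H[u^{(j)}]$ satisfy
\[
 \|H^{(j+1)}-H^{(j)}\|_{C^{k_j}}\leq2^{-j/2}.
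\]
They converge in $C^\infty$ to a function $H$.

Let $Z_j=\Psi_{u^{(j)}}(\T^3\times B_j)$. These sets are compact, $Z_{j+1}$ lies in the interior of $Z_j$, and $H=H^{(j)}$ on $X\setminus Z_j$. In particular $H-y$ has compact support. By Lemma~\ref{lem:HJ}, the open set $X\setminus Z_j$ is invariant under the flow of $H$ and contains no closed orbit. So every closed orbit lies in $Z=\bigcap_jZ_j$.

On $Z_j$ we have $H^{(j)}=H_{b_j}$. Hence, at each point of $Z$, the functions $H$ and $H_0(\theta,y)$ have the same infinite jet. Along an orbit in $Z$ this gives
\[
 \dot\theta=\partial_yH_0(\theta,y)\,(1,\alpha).
\]
If the orbit is closed, then $(1,\alpha)$ times the integral of $\partial_yH_0$ over a period lies in $\Z^3$. So the integral is zero. As $\partial_yH_0\geq0$, the orbit lies in $\{(\theta,y)=(\theta_i,0)\}$ for some $i$.

Conversely, each point of $Z$ of this form is a rest point, with the differential and Hessian stated in the proposition. It remains to count such points. Since $H_{b_j}(\theta_i,0)=0$,
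\[
 \{p:(\theta_i,0,p)\in Z_j\}=\{p:|p-\nabla u_{b_j}(\theta_i,0)|\leq1/j\}.
\]
These closed balls are nested and their radii tend to zero. They therefore have exactly one common point. Its third coordinate is zero, because this is true of their centres. So there is exactly one rest point for each $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use the chart $U$ of Lemma~\ref{lem:chart}, and denote the coordinate on $B^{2n-8}$ by $\eta$. Let $H$ be given by Proposition~\ref{prop:local}, and put $r(\eta)=L|\eta|^2$. On $U$ define
\begin{equation}\label{eq:f}
 f=c_*+\omega_*\delta\,H\Bigl(\theta,\frac y\delta,\frac{p_1}\delta,\frac{p_2}\delta,r(\eta)\Bigr).
\end{equation}
For small $\delta$ and large $L$, the difference $f-f_0$ has compact support in $U$. Extend $f$ by $f_0$ to all of $Q$. Then $U$ is invariant under $\varphi^f$.

In $U$, the function $f$ depends on $\eta$ only through $r$, so $r$ is a first integral. The $T^*\T^3$-component of an orbit follows the flow of $H$ with $p_3=r$, up to constant rescalings of the momenta and of time. A closed orbit must therefore have $r=0$, that is $\eta=0$, and its other component must be one of the $m$ rest points. These $m$ points of $U$ are critical points of $f$. The Hessian there is a multiple of $\dd t^2$, so the linearized flow is unipotent.

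Let $\varepsilon>0$ be small and transcendental. By Lemma~\ref{lem:lift}, the metric $F_{\varepsilon f}$ has exactly $m$ prime closed geodesics over $U$, and all their multipliers equal $1$. Over a neighbourhood of $Q\setminus U$ its dual norm agrees with that of $F_{\varepsilon f_0}$. Since $f_0$ has no critical point in $U$, Proposition~\ref{prop:katok} gives exactly $N_n$ further prime closed geodesics, all irrationally elliptic. Finally, $F_{\varepsilon f}$ tends to the round metric as $\varepsilon\to0$.
\end{proof}

\begin{remark}
If $H$ is replaced by $H^{(j)}$ in \eqref{eq:f}, the resulting metric has exactly $N_n$ prime closed geodesics. Thus the $m$ additional geodesics can be removed by an arbitrarily $C^\infty$-small perturbation. This is why the examples are compatible with upper bounds that count orbits by their local homology.
\end{remark}

\section{A construction with positive entropy}

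In the preceding proof the zero set of $r$ was a point. In this section we replace it by a hypersurface, and arrange that the flow over each rest point is the Hamiltonian flow of $r$.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Since $2n-8\geq4$, there is a star-shaped hypersurface $\Gamma\subset B^{2n-8}$ whose characteristic flow contains a suspended horseshoe. It can be obtained from a small round sphere by perturbing the local return map, which is the identity, in a flow box. Horseshoes persist under small perturbations, and generically all closed characteristics on a fixed compact level are nondegenerate~\cite{Robinson}. We may therefore assume that $\Gamma$ has only countably many closed characteristics.

Take $H$ from Proposition~\ref{prop:local}, with $m=2$, and put
\[
 \widetilde H(\theta,y,p)=H(\theta,y-p_3,p)+p_3.
\]
Then $\widetilde H-y$ has compact support. For fixed $p_3$, the flows of $\widetilde H$ and $H$ differ by a translation of the momenta. So the closed orbits of $\widetilde H$ are the same two rest points in $\{p_3=0\}$. At these points we now have $\partial_{p_3}\widetilde H=1$.

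Choose a smooth function $r$ on $B^{2n-8}$ that has $\Gamma$ as its regular zero level and is sufficiently large outside a compact set. Define $f$ by \eqref{eq:f}, using this $r$ and $\widetilde H$ in place of $H$. As before, every closed orbit of $\varphi^f$ in $U$ lies in one of the two invariant sets $\{\text{rest point}\}\times\Gamma$. On these sets $\varphi^f$ is the Hamiltonian flow of $\omega_*\delta r$. Hence $\varphi^f$ has positive topological entropy. In $U$ it has no rest point and only countably many periodic orbits.

Consider one of these orbits, with minimal period $s$. The flows $\Phi^f$ and $g$ commute, so there is a constant $\varsigma$ such that $\Phi^f_s=g_\varsigma$ on its preimage in $\Sigma$. The flow $g_t\circ\Phi^f_{\varepsilon t}$ has a closed orbit in this preimage only if
\[
 \frac s\varepsilon+\varsigma\in2\pi\Q.
\]
Altogether this happens for only countably many $\varepsilon$. Choose a small transcendental $\varepsilon$ outside this countable set. By Lemma~\ref{lem:lift} and Proposition~\ref{prop:katok}, the metric $F_{\varepsilon f}$ has exactly $N_n$ prime closed geodesics. They are irrationally elliptic, so the metric is bumpy. Its geodesic flow has $\varphi^f_{\varepsilon t}$ as a factor, and therefore has positive topological entropy.
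\end{proof}

\phantomsection
\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem{Anosov} D.~V. Anosov, Geodesics in Finsler geometry, in \emph{Proceedings of the International Congress of Mathematicians (Vancouver, 1974)}, vol.~2, 293--297.

\bibitem{AK} D.~V. Anosov and A.~B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, \emph{Trudy Moskov. Mat. Obshch.} 23 (1970), 3--36.

\bibitem{Arnold} V.~I. Arnold, \emph{Mathematical Methods of Classical Mechanics}, 2nd ed., Springer, 1989.

\bibitem{Bangert} V. Bangert, On the existence of closed geodesics on two-spheres, \emph{Internat. J. Math.} 4 (1993), 1--10.

\bibitem{BangertLong} V. Bangert and Y. Long, The existence of two closed geodesics on every Finsler 2-sphere, \emph{Math. Ann.} 346 (2010), 335--366.

\bibitem{BurnsMatveev} K. Burns and V.~S. Matveev, Open problems and questions about geodesics, \emph{Ergodic Theory Dynam. Systems} 41 (2021), 641--684.

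\bibitem{CGG} E. \c{C}ineli, V.~L. Ginzburg and B.~Z. G\"urel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures, arXiv:2410.13093.

\bibitem{CGG2} E. \c{C}ineli, V.~L. Ginzburg and B.~Z. G\"urel, On the Hofer--Zehnder conjecture for Reeb flows without symmetry, arXiv:2611.17542.

\bibitem{CGHHL} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings and H. Liu, Proof of Hofer--Wysocki--Zehnder's two or infinity conjecture, arXiv:2310.07636.

\bibitem{DLW} H. Duan, Y. Long and W. Wang, The enhanced common index jump theorem for symplectic paths and non-hyperbolic closed geodesics on Finsler manifolds, \emph{Calc. Var. Partial Differential Equations} 55 (2016), Art. 145.

\bibitem{Franks} J. Franks, Geodesics on $S^2$ and periodic points of annulus homeomorphisms, \emph{Invent. Math.} 108 (1992), 403--418.

\bibitem{GGM} V.~L. Ginzburg, B.~Z. G\"urel and L. Macarini, Multiplicity of closed Reeb orbits on prequantization bundles, \emph{Israel J. Math.} 228 (2018), 407--453.

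\bibitem{GMPR} \'A. Gonz\'alez-Prieto, E. Miranda, D. Peralta-Salas and I. Ramos, A smooth counterexample to the Hamiltonian Seifert conjecture in dimension four, arXiv:2612.39742.

\bibitem{GS} V. Guillemin and S. Sternberg, \emph{Symplectic Techniques in Physics}, Cambridge University Press, 1984.

\bibitem{Katok73} A.~B. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 37 (1973), 539--576.

\bibitem{Katok80} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980), 137--173.

\bibitem{Kochergin} A.~V. Kochergin, On mixing in special flows over a shifting of segments and in smooth flows on surfaces, \emph{Mat. Sb.} 96 (1975), 471--502.

\bibitem{Long06} Y. Long, Multiplicity and stability of closed geodesics on Finsler 2-spheres, \emph{J. Eur. Math. Soc.} 8 (2006), 341--353.

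\bibitem{LongWang} Y. Long and W. Wang, Stability of closed geodesics on Finsler 2-spheres, \emph{J. Funct. Anal.} 255 (2008), 620--641.

\bibitem{OpenAI} OpenAI, Infinitely many closed geodesic images on every Riemannian sphere, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Oxtoby} J.~C. Oxtoby, Stepanoff flows on the torus, \emph{Proc. Amer. Math. Soc.} 4 (1953), 982--987.

\bibitem{Robinson} R.~C. Robinson, Generic properties of conservative systems, \emph{Amer. J. Math.} 92 (1970), 562--603.

\bibitem{Russmann} H. R\"ussmann, On optimal estimates for the solutions of linear partial differential equations of first order with constant coefficients on the torus, in \emph{Dynamical Systems, Theory and Applications}, Lecture Notes in Physics 38, Springer, 1975, 598--624.

\bibitem{Shelukhin} E. Shelukhin, On the Hofer--Zehnder conjecture, \emph{Ann. of Math.} 195 (2022), 775--839.

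\bibitem{WYZ} J. Wang, P. Yu and Q. Zhou, Smooth mixing pseudo-rotations of the disc, arXiv:2612.39671.

\bibitem{Wang} W. Wang, On a conjecture of Anosov, \emph{Adv. Math.} 230 (2012), 1597--1617.

\bibitem{Ziller} W. Ziller, Geometry of the Katok examples, \emph{Ergodic Theory Dynam. Systems} 3 (1983), 135--157.

\end{thebibliography}
\end{document}
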